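\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pty}[thm]{Property}
\newtheorem{csq}[thm]{Consequence}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\repdim}{repdim}
\newcommand{\Fg}{\textup{\textbf{(Fg)}}}
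\newcommand{\rrad}{\mathfrak r}
\newcommand{\mo}{\mathfrak o}
\newcommand{\mt}{\mathfrak t}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\M}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\lot}{\otimes^{\mathbf L}}

\begin{document}

\title[(Fg) and the dimension of support varieties]
{A characterisation of algebras of finite Cohen--Macaulay type that satisfy \textbf{(Fg)}, and the dimension of support varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite dimensional algebra with finitely many indecomposable Gorenstein projective modules satisfies Condition \Fg{} if, and only if, it is Gorenstein. This applies to every algebra of finite representation type, and it contains the theorems of Dotsenko, G\'elinas and Tamaroff on monomial algebras and of Dugas on selfinjective algebras. We then prove the Snashall--Solberg conjecture whenever the simple modules have finite syzygy type, and so for all algebras of finite representation type. For an arbitrary finite dimensional algebra, where the conjecture is known to fail, we show that Hochschild cohomology modulo nilpotence has finite Krull dimension, smaller than both the Loewy length and the representation dimension.
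\end{abstract}

\maketitle

\section*{Introduction}

Let $\Lambda$ be a finite dimensional algebra over an algebraically closed field $K$, with radical $\rrad$ and Yoneda algebra $E(\Lambda)=\Ext^*_\Lambda(\Lambda/\rrad,\Lambda/\rrad)$. Let $\cN$ be the ideal of the Hochschild cohomology ring $\HH^*(\Lambda)$ generated by the homogeneous nilpotent elements. Snashall and Solberg \cite{SS} attached to each $\Lambda$-module a support variety inside the spectrum of $\HH^*(\Lambda)/\cN$, and they conjectured that this ring is always finitely generated. It was shown in \cite{EHSST} that these varieties behave much like those of finite groups under the following stronger hypothesis:
\begin{center}
\Fg\quad\begin{minipage}{0.8\linewidth}
$E(\Lambda)$ is a finitely generated module over some commutative Noetherian graded subalgebra of $\HH^*(\Lambda)$ that contains $\HH^0(\Lambda)$.
\end{minipage}
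\end{center}
Two questions are therefore basic to the theory. Which algebras satisfy \Fg? And what can be said of the varieties when \Fg{} fails?

An algebra that satisfies \Fg{} is Gorenstein \cite{EHSST}. The converse is false in general \cite{BGMS}. It was proved by Nagase for Nakayama algebras \cite{Nagase}, and by Dotsenko, G\'elinas and Tamaroff for all monomial algebras \cite{DGT}. For selfinjective algebras of finite representation type it follows from the periodicity theorem of Dugas \cite{Dugas}. A second necessary condition, due to Erdmann and Solberg \cite{ES}, is that the graded centre $Z_{\gr}(E(\Lambda))$ be Noetherian with $E(\Lambda)$ finitely generated over it. They showed that it is sufficient for Koszul algebras. Jawad, Snashall and Taillefer \cite{JST} showed that it is sufficient for $d$-Koszul monomial algebras and for most $(D,A)$-stacked monomial algebras, and they translated it into a condition on the relations.

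As for the second question, Green, Snashall and Solberg proved the conjecture for selfinjective algebras of finite representation type \cite{GSS1} and for monomial algebras \cite{GSS2}. Xu then found a counterexample \cite{Xu}, and Wang and Zhou have recently given a symmetric one \cite{WZ}. As far as we know, it has remained open whether support varieties even have finite dimension in general.

The first aim of this paper is to show that the results above on monomial and selfinjective algebras depend only on a finiteness property of syzygies. We say that $\Lambda$ has finite Cohen--Macaulay type, or is \emph{CM-finite}, if it has finitely many indecomposable Gorenstein projective modules up to isomorphism. All algebras of finite representation type and all monomial algebras are CM-finite. We prove in Theorem~\ref{tm:characterisations} that the following conditions are equivalent for a CM-finite algebra $\Lambda$, in any characteristic:
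\begin{enumerate}[label=\textbf{(C\arabic*)}]
\item\label{c:fg} $\Lambda$ satisfies \Fg.
\item\label{c:gor} $\Lambda$ is Gorenstein.
\item\label{c:Z} $Z_{\gr}(E(\Lambda))$ is Noetherian and $E(\Lambda)$ is finitely generated over it.
\item\label{c:z} Both $\HH^*(\Lambda)$ and $E(\Lambda)$ are finitely generated modules over the subalgebra generated by one homogeneous element of $\HH^*(\Lambda)$ of positive even degree.
\end{enumerate}
The main step is Theorem~\ref{tm:sufficient}, which states that the minimal bimodule resolution of a CM-finite Gorenstein algebra is eventually periodic. This is a noncommutative counterpart of Herzog's theorem that a Gorenstein local ring of finite Cohen--Macaulay type is a hypersurface \cite{Herzog}.

Our second aim is to obtain finiteness results with no hypothesis on cohomology. Theorem~\ref{tm:SS} proves the Snashall--Solberg conjecture whenever the syzygies of $\Lambda/\rrad$ involve only finitely many indecomposable modules. This settles it for all algebras of finite representation type, and gives a short common proof of the two cases in \cite{GSS1,GSS2}. Theorem~\ref{tm:dimension} then shows that \emph{every} non-semisimple finite dimensional algebra satisfies
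\[
\dim \HH^*(\Lambda)/\cN\ \leqslant\ \min\{\ell\ell(\Lambda),\ \repdim\Lambda\}-1,
\]
where $\dim$ is the Krull dimension, $\ell\ell$ the Loewy length and $\repdim$ Auslander's representation dimension. Moreover, $\Lambda$ is wild as soon as the left hand side is at least $3$. Statements of this kind were known under finite generation hypotheses such as \Fg, see \cite{Bergh,BIKO,BS,FW}. In particular, all support varieties have finite dimension, and so does the cohomology ring of every finite dimensional Hopf algebra.

Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:CM} we prove that \ref{c:fg}--\ref{c:z} are equivalent. As in the work of Buchweitz \cite{Buchweitz} and Dugas \cite{Dugas}, we compare $\Lambda$ with a stable Auslander algebra; here the comparison goes through a differential graded quotient, so that no covering or classification of $\Lambda$ is required. Section~\ref{sec:general} deals with algebras that need not satisfy \Fg{} and is independent of Section~\ref{sec:CM}. Two lemmas on mesh relations are proved in the appendix.

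\subsubsection*{General assumptions} The field $K$ is algebraically closed, of any characteristic, and $\otimes$ means $\otimes_K$. The algebra $\Lambda$ is finite dimensional, indecomposable and not semisimple. We put $S=\Lambda/\rrad$ and $\Lambda^e=\Lambda^{\mathrm{op}}\otimes\Lambda$. Modules over finite dimensional algebras are finitely generated, and are right modules unless stated otherwise. Complexes are graded cohomologically. An arrow $\alpha$ goes from $\mo(\alpha)$ to $\mt(\alpha)$, and paths are composed like maps, from right to left.

\section{Some background on Hochschild cohomology and Gorenstein projective modules}\label{sec:background}

\subsection{The action of $\HH^*(\Lambda)$}

The ring $\HH^*(\Lambda)=\Ext^*_{\Lambda^e}(\Lambda,\Lambda)$ is graded commutative, so $\HH^*(\Lambda)/\cN$ is commutative. An element of $\HH^n(\Lambda)$ gives a natural morphism $X\to X[n]$ for each $X$ in the bounded derived category $D^b(\Lambda)$. In this way $\Hom^*(X,X')=\bigoplus_i\Hom_{D^b(\Lambda)}(X,X'[i])$ is a graded module over the even part of $\HH^*(\Lambda)$, and composition is bilinear.

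\begin{pty}[{\cite[Section 4]{SS}}]\label{pty:kernel}
The kernel of the ring homomorphism $\HH^*(\Lambda)\to E(\Lambda)$ is a nilpotent ideal.
\end{pty}

The algebra $\Lambda$ is \emph{Gorenstein} if it has finite injective dimension on both sides. In that case $\Lambda^e$ is Gorenstein too \cite{AR}. The next lemma is well known (compare \cite{DGT}).

\begin{lem}\label{lm:periodic}
Suppose that $\Lambda$ is Gorenstein and that $\Omega^{m+n}_{\Lambda^e}\Lambda\cong\Omega^m_{\Lambda^e}\Lambda$ for some $m\geqslant0$ and $n\geqslant1$. Then $\Lambda$ satisfies \ref{c:z}.
\end{lem}

\begin{proof}
Replacing $n$ by a multiple, we may assume that $n$ is even and larger than the injective dimension of $\Lambda^e$. Dimension shifting then gives $\HH^n(\Lambda)\cong\Ext^{n+m}_{\Lambda^e}(\Lambda,\Omega^m\Lambda)$. Let $z$ correspond to the class of an isomorphism $f\colon\Omega^{m+n}\Lambda\to\Omega^m\Lambda$. For a bimodule $X$ and $i>m$, multiplication by $z$ on $\Ext^i_{\Lambda^e}(\Lambda,X)=\Ext^{i-m}_{\Lambda^e}(\Omega^m\Lambda,X)$ is induced by $\pm f$, so it is a bijection onto $\Ext^{i+n}_{\Lambda^e}(\Lambda,X)$. Now take $X=\Lambda$ and $X=\Hom_K(S,S)$.
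\end{proof}

\subsection{Gorenstein projective modules}\label{subsec:GP}

A module is \emph{Gorenstein projective} if it is a module of cycles in an acyclic complex of projective modules that stays acyclic under $\Hom_\Lambda(-,\Lambda)$. These modules form a Frobenius category $\cG$, whose stable category $\cT$ is triangulated. Over a monomial algebra the second syzygies involve only finitely many indecomposable modules \cite{ZH}, so monomial algebras are CM-finite.

Suppose that $\Lambda$ is Gorenstein and CM-finite. Let $T_x$, for $x\in\Gamma_0$, be the indecomposable non-projective objects of $\cG$, and put
\[
T=\Lambda\oplus\bigoplus_{x\in\Gamma_0}T_x,\qquad C=\End_\Lambda(T),\qquad A=C/CeC=\cT(T,T),
\]
where $e\in C$ is the projection onto $\Lambda$. Thus $eCe=\Lambda$. We write $e_x$ for the projection onto $T_x$.

\begin{pty}[\cite{AR,Bel}]\label{pty:GP}
The algebra $C$ has finite global dimension. Each $T_x$ is the last term of an almost split sequence $0\to T_{\tau x}\to V_x\to T_x\to0$ in $\cG$, where $\tau$ is a permutation of $\Gamma_0$, and these sequences give the Auslander--Reiten triangles of $\cT$.
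\end{pty}

\subsection{Mesh algebras}

Let $\Gamma$ be the Auslander--Reiten quiver of $\cT$. For an arrow $\alpha\colon w\to x$, let $\sigma\alpha\colon\tau x\to w$ be the corresponding arrow, so that $\sigma^2\alpha=\tau\alpha$. The \emph{mesh algebra} of $\Gamma$ is
\[
\M=K\Gamma/(m_x\mid x\in\Gamma_0),\qquad m_x=\sum_{\mt(\alpha)=x}\alpha\,\sigma(\alpha),
\]
graded by the length of paths. By a component of $\Gamma$ we mean a connected component as a translation quiver. Both $A$ and $\M$ are products indexed by the components.

\begin{pty}[\cite{XZ,Amiot}]\label{pty:Amiot}
Each component of $\Gamma$ has the form $\ZZ\Delta/G$, where $\Delta$ is a simply laced Dynkin diagram and $G$ is an infinite cyclic, weakly admissible group of automorphisms of $\ZZ\Delta$. In particular $G$ acts freely and $\Gamma$ has no multiple arrows. The mesh category of $\ZZ\Delta$ covers the corresponding category of indecomposable objects of $\cT$, so that $\dim_K A=\dim_K\M$.
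\end{pty}

We call a component \emph{trivial} if $\Delta=\mathbb A_1$. It is then a single $\tau$-orbit without arrows, and the corresponding factors of $A$ and $\M$ are products of copies of $K$.

\begin{pty}[\cite{AS}, see also \cite{BBK,Dugas2}]\label{pty:mesh-periodic}
The mesh algebra $B$ of a non-trivial component is periodic, that is, $\Omega^N_{B^e}B\cong B$ for some $N\geqslant1$.
\end{pty}

Let $\widehat{K\Gamma}$ be the completed path algebra and let $J$ be its radical.

\begin{csq}\label{csq:presentation}
\begin{enumerate}[(1)]
\item The algebra $A$ is the quotient of $\widehat{K\Gamma}$ by the closed ideal generated by elements $r_x\in e_x\widehat{K\Gamma}e_{\tau x}$ with $r_x\equiv m_x\pmod{J^3}$. For the radical filtration, $\gr A=\M$.
\item If $\car K=0$, there is an isomorphism $A\cong\M$ that fixes the vertices.
\end{enumerate}
\end{csq}

\begin{proof}
We may work in one non-trivial component.

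(1) A choice of irreducible morphisms gives a surjection $\widehat{K\Gamma}\to A$, with kernel $I\subseteq J^2$. The arrows $\alpha$ that end at $x$ form a minimal right almost split morphism. Complete it to an Auslander--Reiten triangle. The components of the first morphism are irreducible, so they lift to elements $b_\alpha\equiv c_\alpha\sigma(\alpha)\pmod{J^2}$ with $c_\alpha\in K^\times$. Put $r_x=\sum\alpha b_\alpha\in I$. If $\sum\alpha\rho_\alpha\in e_xI$, the exactness of $\cT(T,-)$ on the triangle gives an element $u$ with $\rho_\alpha\equiv b_\alpha u\pmod I$ for all $\alpha$. Hence $I=(r_x\mid x\in\Gamma_0)+JI$, and the $r_x$ generate $I$ as a closed ideal. By Lemma~\ref{lm:scalars} we can rescale the arrows and the $r_x$ so that every $c_\alpha$ is $1$. Then $\gr A$ is a quotient of $\M$, and the two are equal by Property~\ref{pty:Amiot}.

(2) Suppose that $r_x\equiv m_x+f_x\pmod{J^{d+1}}$ for all $x$, with $f_x$ homogeneous of length $d\geqslant3$. By Lemma~\ref{lm:rigid} we can write $f_x=D(m_x)+\sum u\,m_w\,v$, where $D$ is a derivation of degree $d-2$ that vanishes on the vertices and each term $u\,m_w\,v$ has length $d$. Replace $r_x$ by $r_x-\sum u\,r_w\,v$. This does not change the closed ideal generated, since the correction lies in $JI+IJ$. After applying the automorphism $\alpha\mapsto\alpha-D(\alpha)$, we have $r_x\equiv m_x\pmod{J^{d+1}}$. We repeat this until $J^d$ vanishes in both $A$ and $\M$.
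\end{proof}

\section{Characterisations of CM-finite algebras that satisfy \textbf{(Fg)}}\label{sec:CM}

\subsection{Notation and properties of the derived quotient}

In this subsection and the next, $\Lambda$ is Gorenstein and CM-finite. If $\Gamma$ is empty then $\Lambda$ has finite global dimension and its bimodule resolution is finite, so we assume that $\Gamma$ is not empty. Put $k=A/\rad A$, and let $k_x$ be the simple left or right $A$-module at $x$.

\begin{lem}\label{lm:tor}
The left and right $C$-modules $k_x$ have projective dimension $2$. The space $\Tor_2^C(k_x,k_w)$ is $K$ if $w=\tau x$ and is $0$ otherwise. The spaces $\Tor^C_2(k_x,A)$ and $\Tor_2^C(A,k_x)$ have dimension $1$.
\end{lem}

\begin{proof}
Applying $\Hom_\Lambda(T,-)$ to the almost split sequence ending at $T_x$ gives the minimal projective resolution of the right module $k_x$. It follows that $\Tor_2^C(k_x,A)$ is the kernel of $\cT(T,T_{\tau x})\to\cT(T,V_x)$. This is the cokernel of $\cT(T,\Omega V_x)\to\cT(T,\Omega T_x)$, which is simple. For left modules, apply $\Hom_\Lambda(-,T)$ to the almost split sequence starting at $T_x$.
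\end{proof}

Let $Q$ be Drinfeld's quotient of $C$ by $e$, see \cite{Drinfeld}. This is the differential graded (dg) algebra obtained from $C$ by freely adjoining an element $h=ehe$ of degree $-1$ with $dh=e$. We have $Q^0=C$, $Q^{-i}=Ce\otimes\Lambda^{\otimes(i-1)}\otimes eC$ for $i\geqslant1$, and $H^0(Q)=A$. The differential is that of the bar resolution of $\Lambda$. So if $\cP$ is the minimal projective $\Lambda^e$-resolution of $\Lambda$, there is a triangle
\begin{equation}\label{eq:triangle}
U\longrightarrow C\longrightarrow Q\longrightarrow U[1],\qquad U=Ce\otimes_\Lambda\cP\otimes_\Lambda eC,
\end{equation}
in the derived category $D(C^e)$. If $X$ is a left $A$-module then $U\otimes_CX=0$, so $Q\lot_CX\cong X$. Therefore, for any right $A$-module $X'$,
\begin{equation}\label{eq:epi}
X'\lot_QX\cong X'\lot_CX.
\end{equation}

We shall use two general facts about a dg algebra $R$ in degrees at most $0$ with $H^0(R)=A$. The first is Nakayama's lemma: a dg module $X$ whose cohomology is bounded above is acyclic if $k\lot_RX$ is. Indeed, the top non-zero cohomology of $X$ would be an $A$-module equal to its radical. For the second, let $I_R$ be the kernel of $R\to A$. Its cohomology is that of $R$ in negative degrees, and the triangle $A\lot_RI_R\to A\to A\lot_RA$ gives natural isomorphisms of bimodules
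\begin{equation}\label{eq:low}
H^0(A\lot_RA)=A,\qquad H^{-1}(A\lot_RA)=0,\qquad H^{-2}(A\lot_RA)=H^{-1}(R).
\end{equation}

\begin{prop}\label{prop:HQ}
Put $Y=H^{-1}(Q)$.
\begin{enumerate}[(1)]
\item There is an exact sequence of $A$-bimodules $0\to Y\to F_2\to F_1\to F_0\to A\to0$, with each $F_i$ projective and $F_2=\bigoplus_xAe_x\otimes e_{\tau x}A$. We have $Y\cong\Omega^3_{A^e}A$ on the non-trivial components and $Y=F_2$ on the trivial ones.
\item The left $A$-module $Y$ is free of rank one. If $y$ is any generator, then $ya=\varphi(a)y$ defines an automorphism $\varphi$ of $A$, and $H^*(Q)$ is the skew polynomial ring $A[y;\varphi]$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider the minimal complex of projective $A$-bimodules that represents $A\lot_QA$. By \eqref{eq:epi}, the multiplicity of $Ae_x\otimes e_wA$ in degree $-i$ is $\dim_K\Tor_i^C(k_x,k_w)$. By Lemma~\ref{lm:tor} the complex has three terms $F_2\to F_1\to F_0$, with $F_2$ as stated, and \eqref{eq:low} gives the exact sequence. On a trivial component, $F_1=0$. On a non-trivial component the $r_x$ form a minimal set of relations, because their quadratic parts are linearly independent. So $F_2$ is the term of degree $2$ in the minimal resolution of $A$.

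(2) The sequence splits on each side, so $Y$ is projective on each side and $k_x\otimes_AY=\Tor_2^C(k_x,A)$. This has dimension $1$ for all $x$. Since $A$ is basic, $Y\cong A$ as a left module, and in the same way as a right module. In particular the right module $Y$ is faithful, so the endomorphism $\varphi$ is injective, hence bijective.

As $A\lot_QA$ has no cohomology below degree $-2$, we have $A\lot_QI_Q\cong Y[1]$. Right multiplication by a cocycle representing $y$ is a morphism of left dg modules $Q[1]\to I_Q$, and it becomes an isomorphism under $A\lot_Q-$. By Nakayama's lemma it is a quasi-isomorphism. Thus $H^{-i}(Q)$ is free on $y^i$ for all $i\geqslant0$.
\end{proof}

\subsection{The Gorenstein condition is sufficient for $\Lambda$ to satisfy \textbf{(Fg)}}

By a \emph{periodicity morphism} we mean a morphism $Q[n]\to Q$ in $D(C^e)$, with $n\geqslant1$, that is bijective on cohomology in all degrees at most $-n$. We construct one first in positive characteristic and then in characteristic zero.

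\begin{lem}\label{lm:order}
If $\car K=p>0$, then $y$ can be chosen so that $\varphi$ has finite order.
\end{lem}

\begin{proof}
We may work in one component. A product of finitely many copies of $K$ has finitely many automorphisms, so we assume that the component is not trivial. For $B=A$ and $B=\M$, the relations $r_x$ and $m_x$ respectively give the usual exact sequence
\[
0\to Y(B)\to\bigoplus_xBe_x\otimes e_{\tau x}B\xrightarrow{\ \partial_B\ }\bigoplus_\alpha Be_{\mt(\alpha)}\otimes e_{\mo(\alpha)}B\to\bigoplus_xBe_x\otimes e_xB\to B\to0,
\]
where $\partial_B$ replaces each arrow of a relation in turn by a tensor sign. We have $Y(A)\cong Y$. For the radical filtrations, shifted by $2$ on the source of $\partial_A$ and by $1$ on its target, Consequence~\ref{csq:presentation} gives $\gr\partial_A=\partial_\M$. Therefore $\gr Y\subseteq Y(\M)$, and equality holds by counting dimensions in the two sequences.

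The sequences split on each side, so the same count shows that $k_x\otimes_\M Y(\M)$ and $Y(\M)\otimes_\M k_x$ have dimension $1$. Hence $Y(\M)$ is free of rank one on each side. It is graded and defined over $\mathbb F_p$. For each $x$ choose a homogeneous element $y_x\in e_xY(\M)e_{x'}$, defined over $\mathbb F_p$, that spans $k_x\otimes_\M Y(\M)$; here $x'$ is the vertex of this simple right module. Then $y_0=\sum y_x$ is a generator. The automorphism $\varphi_0$ of $\M$ given by $y_0a=\varphi_0(a)y_0$ is defined over $\mathbb F_p$, so it has finite order.

For an arrow $\alpha\colon w'\to x'$, the equation $y_x\alpha=\varphi_0(\alpha)y_w$ shows that $\varphi_0(\alpha)$ is homogeneous of degree $1+\deg y_x-\deg y_w$. Since $\varphi_0$ is an automorphism, this degree is $1$. The quiver is connected, so $y_0$ is homogeneous. Lift it to $y\in Y$. Then $y$ generates $Y$, and $\gr\varphi=\varphi_0$. So a power of $\varphi$ is unipotent, and in characteristic $p$ this implies that $\varphi$ has finite order.
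\end{proof}

\begin{prop}\label{prop:p}
If $\car K=p>0$, there is a periodicity morphism.
\end{prop}

\begin{proof}
Choose $y$ as in Lemma~\ref{lm:order} and an even integer $n>0$ with $\varphi^n=1$. Then $\iota=y^n$ is central in $H^*(Q)$. The Hochschild cochains $\prod_{i\geqslant0}\Hom_K(C^{\otimes i},Q)$ form a dg algebra with a complete filtration by $i$. This gives a multiplicative spectral sequence with $E_2^{i,j}=\HH^i(C,H^j(Q))$. The bimodule $H^j(Q)$ has composition factors of the form $\Hom_K(k_x,k_w)$, and $\HH^i(C,\Hom_K(k_x,k_w))=\Ext^i_C(k_x,k_w)$. By Lemma~\ref{lm:tor}, $E_2^{i,j}=0$ for $i\geqslant3$.

The element $\iota\in E_2^{0,-n}$ is central in $E_2$, so $d_2(\iota^p)=p\,\iota^{p-1}d_2(\iota)=0$. Thus $\iota^p$ is represented by a cochain whose coboundary has filtration at least $3$. If a coboundary has filtration $i\geqslant3$, the vanishing of $E_2^{i,*}$ allows us to correct the cochain by a term of filtration at least $i-1$ so that its coboundary has filtration at least $i+1$. By completeness, $\iota^p$ is represented by a cocycle, that is, by a morphism $C[pn]\to Q$ in $D(C^e)$. The composite $Q[pn]=C[pn]\lot_CQ\to Q\lot_CQ\to Q$ induces multiplication by $y^{pn}$ on $H^*(Q)=A[y;\varphi]$, so it is a periodicity morphism.
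\end{proof}

In characteristic zero we remove the obstruction by means of a grading. Let $P$ be the dg algebra obtained from $K\Gamma$ by freely adjoining arrows $t_x\colon\tau x\to x$ of degree $-1$ with $dt_x=m_x$. It has a second grading, by \emph{weight}, in which the arrows of $\Gamma$ have weight $1$ and the $t_x$ have weight $2$. The following lemma is a form of the description of dg Auslander algebras by Kalck and Yang \cite{KY}.

\begin{lem}\label{lm:model}
If $\car K=0$, there is a quasi-isomorphism of dg algebras $\psi\colon P\to Q$.
\end{lem}

\begin{proof}
Identify $A$ with $\M=H^0(P)$ by Consequence~\ref{csq:presentation}. Send the vertices to the idempotents $e_x$, adding $e$ to one of them so that $\psi(1)=1$. Send each arrow $w\to x$ of $\Gamma$ to a lift in $e_xCe_w$. Then $\psi(m_x)$ is a coboundary, and we choose $\psi(t_x)\in e_xQ^{-1}e_{\tau x}$ with $d\psi(t_x)=\psi(m_x)$. On a trivial component $m_x=0$, and there we require $\psi(t_x)$ to represent a basis element of $e_xYe_{\tau x}=K$.

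For $R=P$ and $R=Q$, it follows from \eqref{eq:low} that $\Tor_i^R(k,k)=\Tor^A_i(k,k)$ for $i\leqslant1$ and that there is a natural exact sequence
\[
k\otimes_AH^{-1}(R)\otimes_Ak\longrightarrow\Tor_2^R(k,k)\longrightarrow\Tor_2^A(k,k)\longrightarrow0.
\]
By \eqref{eq:epi} and Lemma~\ref{lm:tor}, $\Tor_2^Q(k,k)$ is the sum of the lines $\Tor_2^Q(k_x,k_{\tau x})$. On a non-trivial component such a line maps isomorphically onto $\Tor_2^A(k_x,k_{\tau x})\neq0$. On a trivial component it is spanned by the image of $\psi(t_x)$. Hence $\Tor_2^P(k,k)\to\Tor_2^Q(k,k)$ is surjective. Since $P$ is a path algebra whose differential has no linear part, the $t_x$ give a basis of $\Tor_2^P(k,k)$, and $\Tor_i^P(k,k)=0$ for $i\geqslant3$. Therefore $k\lot_Pk\to k\lot_Qk$ is an isomorphism.

Nakayama's lemma over $Q$ now shows that $k\lot_PQ\to k$ is an isomorphism. Nakayama's lemma over $P$ then shows that the cone of $\psi$ is acyclic.
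\end{proof}

\begin{prop}\label{prop:0}
If $\car K=0$, there is a periodicity morphism.
\end{prop}

\begin{proof}
By Lemma~\ref{lm:model}, it suffices to construct a morphism $P[n]\to P$ in $D(P^e)$ with the required effect on cohomology; we then transport it to $D(Q^e)$ and restrict it to $C^e$. The algebra $P$ is a product over the components, and we may pass to powers of such morphisms. So we assume that there is one component. If it is trivial, with $s$ vertices, we multiply by the central cocycle $(\sum t_x)^{2s}$.

Suppose that the component is not trivial. By Proposition~\ref{prop:HQ}, $H^{-n}(P)\cong Y^{\otimes_An}\cong\Omega^{3n}_{A^e}A$. By Property~\ref{pty:mesh-periodic} this bimodule is isomorphic to $A$ for some even $n>0$. Its elements that commute with $A$ form a weight graded module, free of rank one over the local ring $Z(A)$. Hence $H^{-n}(P)$ has a generator that commutes with $A$ and is homogeneous, of weight $\omega$ say. Represent it by a cocycle $\iota\in\bigoplus_xe_xP^{-n}e_x$ of weight $\omega$.

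The $m_x$ are linearly independent, so $H^{-1}(P)$ lies in weights at least $3$. As $H^{-n-1}(P)=\iota H^{-1}(P)$, we obtain
\begin{equation}\label{eq:weight}
H^{-n-1}(P)\text{ is zero in weight }\omega+2.
\end{equation}
We now define a derivation $\theta$ of $P$, of degree $-n-1$ and vanishing on the vertices, with $d\theta+\theta d=[\iota,-]$. For each arrow $\alpha$ of $\Gamma$ the commutator $[\iota,\alpha]$ is a coboundary, and we choose $\theta(\alpha)$ of weight $\omega+1$ with $d\theta(\alpha)=[\iota,\alpha]$. Then $d\theta(m_x)=[\iota,m_x]=d[\iota,t_x]$. So $[\iota,t_x]-\theta(m_x)$ is a cocycle of degree $-n-1$ and weight $\omega+2$. By \eqref{eq:weight} it is the coboundary of an element, which we take as $\theta(t_x)$.

Let $W$ be the span of all the arrows of $P$. The $P$-bimodule $P$ is resolved by the cone of $P\otimes_kW\otimes_kP\to P\otimes_kP$. Up to sign, the equations $d\iota=0$ and $d\theta+\theta d=[\iota,-]$ say that $(\iota,\theta)$ is a chain map of degree $-n$ from this cone to $P$. It induces multiplication by $\iota$ on cohomology, and the class of $\iota$ is $y^n$ times a unit of $A$.
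\end{proof}

\begin{thm}\label{tm:sufficient}
Let $\Lambda$ be a CM-finite Gorenstein algebra. Then $\Omega^{m+n}_{\Lambda^e}\Lambda\cong\Omega^m_{\Lambda^e}\Lambda$ for some $m\geqslant0$ and $n\geqslant1$, and $\Lambda$ satisfies \Fg.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:p} and~\ref{prop:0} there is a periodicity morphism $Q[n]\to Q$. Its cone has finite dimensional total cohomology. By Property~\ref{pty:GP}, and because $K$ is algebraically closed, $C^e$ has finite global dimension. So this cone is a perfect complex over $C^e$, and so is $C$. By \eqref{eq:triangle}, all three morphisms in
\[
U[n+1]\longleftarrow Q[n]\longrightarrow Q\longrightarrow U[1]
\]
have perfect cones.

Represent them by chain maps between minimal, bounded above complexes of projective $C^e$-modules. In all sufficiently low degrees these chain maps are bijective modulo the radical, and hence bijective. The complex $U$ is already minimal, since $\cP$ is. Thus the complexes $U[n]$ and $U$ are isomorphic in sufficiently low degrees. Since $eUe=\cP$, the same is true of $\cP[n]$ and $\cP$, and this is the first assertion. Lemma~\ref{lm:periodic} now gives an element $z$ as in \ref{c:z}, and \Fg{} holds for the subalgebra generated by $\HH^0(\Lambda)$ and $z$.
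\end{proof}

\subsection{Conditions equivalent to \textbf{(Fg)} for a CM-finite algebra}

\begin{thm}\label{tm:characterisations}
Let $\Lambda$ be a CM-finite algebra, for instance a monomial algebra or an algebra of finite representation type. Then \ref{c:fg}, \ref{c:gor}, \ref{c:Z} and \ref{c:z} are equivalent.
\end{thm}

One implication remains to be proved, and it holds without the CM-finite hypothesis. Some care is needed, since a central element of $E(\Lambda)$ need not act on $D^b(\Lambda)$.

\begin{lem}\label{lm:Z}
A finite dimensional algebra $\Lambda$ that satisfies \ref{c:Z} is Gorenstein.
\end{lem}

\begin{proof}
The ring $E=E(\Lambda)$ is a finitely generated module over a subalgebra generated by finitely many homogeneous central elements of positive even degrees. So $E$ is Noetherian. By induction on length, $\Ext^*_\Lambda(S,X)$ is a finitely generated $E$-module for each module $X$. Let $z\colon S\to S[n]$ be one of these central elements. We show that $z$ acts nilpotently on $\Ext^*_\Lambda(S,\Lambda)$.

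Let $V$ be the cone of $z$ and let $\mathcal V$ be the thick subcategory of $D^b(\Lambda)$ that it generates. As $z$ is central, the $E$-modules $\Hom^*(V,S)$ and $\Hom^*(S,V)$ are annihilated by $z^2$. So $z$ acts nilpotently on $\Hom^*(X,S)$ and $\Hom^*(S,X)$ for all $X$ in $\mathcal V$, and it suffices to show that $\Lambda$ is in $\mathcal V$.

A morphism $\Lambda\to S[i]$ in the Verdier quotient $D^b(\Lambda)/\mathcal V$ is a fraction $fs^{-1}$, where $s\colon X\to\Lambda$ has its cone in $\mathcal V$. Then $\Hom^*(X,S)[z^{-1}]\cong\Hom^*(\Lambda,S)[z^{-1}]=0$, so $z^jf=0$ for some $j$. Since $z$ is invertible in the quotient, the fraction is zero. As $S$ generates the quotient, $\Lambda$ is zero there and therefore lies in $\mathcal V$.

It follows that $\Ext^*_\Lambda(S,\Lambda)$ is finite dimensional, so $\Lambda$ has finite injective dimension as a right module. The same argument applies to $\Lambda^{\mathrm{op}}$, whose Yoneda algebra is $E^{\mathrm{op}}$.
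\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:characterisations}]
Theorem~\ref{tm:sufficient} and Lemma~\ref{lm:periodic} give \ref{c:gor}$\Rightarrow$\ref{c:z}, and \ref{c:z}$\Rightarrow$\ref{c:fg} is clear. The implication \ref{c:fg}$\Rightarrow$\ref{c:Z} is in \cite{ES}, and \ref{c:Z}$\Rightarrow$\ref{c:gor} is Lemma~\ref{lm:Z}.
\end{proof}

In finite representation type, \Fg{} can therefore be tested by a finite calculation.

\begin{corollary}
An algebra with $s$ indecomposable modules, where $s$ is finite, satisfies \Fg{} if, and only if, the $s$-th syzygies of its injective left and right modules are zero.
\end{corollary}

\begin{proof}
If a module has finite projective dimension $j$, then its syzygies have indecomposable summands of projective dimensions $j,j-1,\ldots,0$. Hence $j<s$, and the condition is equivalent to \ref{c:gor}.
\end{proof}

\begin{example}
Endomorphism algebras of cluster-tilting objects in $2$-Calabi--Yau triangulated categories are Gorenstein \cite{KR}. So those of finite representation type, such as the cluster-tilted algebras of Dynkin type, satisfy \Fg. In general they are neither monomial nor selfinjective.
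\end{example}

\begin{remark}
Theorem~\ref{tm:sufficient} does not extend to tame algebras: the selfinjective algebra $K\langle a,b\rangle/(a^2,b^2,ab+qba)$ does not satisfy \Fg{} if $q\in K^\times$ is not a root of unity \cite{BGMS}. Nor is it enough that the syzygies of the simple modules involve finitely many indecomposable modules. Indeed, Enomoto \cite{Enomoto} has constructed a selfinjective algebra that is not periodic although its simple modules have period four, and such an algebra cannot satisfy \Fg{} by \cite{GSSZ}.
\end{remark}

\section{Support varieties for algebras that need not satisfy \textbf{(Fg)}}\label{sec:general}

\subsection{The Snashall--Solberg conjecture in finite syzygy type}

We say that $S$ has \emph{finite syzygy type} if there are, up to isomorphism, finitely many indecomposable non-projective summands $M_1,\ldots,M_s$ of the modules $\Omega^nS$ with $n\geqslant0$. This holds for all algebras of finite representation type and for all monomial algebras.

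\begin{thm}\label{tm:SS}
Suppose that $S$ has finite syzygy type. Then $\HH^*(\Lambda)/\cN$ is isomorphic to a graded subalgebra of the product of $s$ copies of $K[t]$, where $\deg t=1$. It is a finitely generated algebra of Krull dimension at most $1$.
\end{thm}

\begin{proof}
Let $W$ be the kernel of the multiplication $\Lambda\otimes\Lambda\to\Lambda$, and write $W^n$ for its $n$-th tensor power over $\Lambda$. Normalised Hochschild $n$-cocycles are the bimodule maps $W^n\to\Lambda$, coboundaries factor through projective bimodules, and the cup product is the tensor product of maps \cite{CQ}. On the stable category of $\Lambda$-modules we take $\Omega=-\otimes_\Lambda W$. Then $z\in\HH^n(\Lambda)$ defines a natural transformation $z_M\colon\Omega^nM\to M$ on this category, and
\begin{equation}\label{eq:cup}
(zz')_M=z_M\circ z'_{\Omega^nM}.
\end{equation}

Let $\cQ$ be the syzygy quiver \cite{Cibils}, with vertices $1,\ldots,s$ and with arrows given by fixed stable isomorphisms $\Omega M_i\cong\bigoplus_{\alpha\colon j\to i}M_j$. Iterating these, we decompose $\Omega^nM_i$ into summands indexed by the paths $p$ of length $n$ that end at $i$. The inclusions $\eta_p\colon M_{\mo(p)}\to\Omega^nM_i$ satisfy $\eta_{pq}=\Omega^{m}(\eta_p)\circ\eta_q$, where $m$ is the length of $q$. For $z\in\HH^n(\Lambda)$ put
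\[
z(p)=z_{M_i}\circ\eta_p\colon M_{\mo(p)}\longrightarrow M_i.
\]
If $z'\in\HH^m(\Lambda)$, then \eqref{eq:cup} and naturality give
\begin{equation}\label{eq:paths}
(zz')(pq)=z(p)\circ z'(q).
\end{equation}
When $p$ is a cycle at $i$, let $\overline{z(p)}\in K$ be the residue of $z(p)$ in the local stable endomorphism ring of $M_i$. Define
\[
\chi_i(z)=\sum_p\overline{z(p)}\,p\ \in\ e_i\,K\cQ\,e_i,
\]
where the sum is over the cycles of length $n$ at $i$. An endomorphism of $M_i$ that factors through $M_j$ with $j\neq i$ has residue $0$. So \eqref{eq:paths} shows that $\chi_i$ is a homomorphism of graded algebras. It vanishes on $\cN$, because $e_iK\cQ e_i$ is a domain.

Conversely, suppose that $z$ has degree $n>0$ and that $\chi_i(z)=0$ for all $i$. Then all the $z(p)$ are radical morphisms between the $M_j$. By \eqref{eq:paths} there is an integer $r$ such that $(z^r)_{M_i}=0$ for all $i$, and hence $(z^r)_S=0$ in the stable category. So the image of $z^r$ in $E(\Lambda)$ comes from $\Ext^{rn}_\Lambda(S,F)$ along a map $F\to S$ with $F$ projective. Since $z$ acts as zero on $F$, the image of $z^{r+1}$ in $E(\Lambda)$ is zero. By Property~\ref{pty:kernel}, $z$ is nilpotent. The degree zero part of $\HH^*(\Lambda)/\cN$ is $K$. Therefore $H=\HH^*(\Lambda)/\cN$ embeds in the product of the images $H_i$ of the $\chi_i$.

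Each $H_i$ is a commutative graded domain. Let $f,g\in H_i$ be homogeneous of the same degree. Cutting paths in the middle turns the equation $fg=gf$ into $f\otimes g=g\otimes f$, so $f$ and $g$ are linearly dependent. Thus the ring of homogeneous fractions of $H_i$ is $K$ or a Laurent polynomial ring in one variable, and $H_i$ embeds in $K[t]$.

Finally, choose a degree $m>0$ in which all the $H_i$ other than $K$ are non-zero. As $K$ is infinite, some $z\in H^m$ has non-zero image in all of these. Then $\prod_iH_i$ is a finitely generated $K[z]$-module, and so is its submodule $H$.
\end{proof}

\subsection{The dimension of support varieties for an arbitrary algebra}

The \emph{representation dimension} of $\Lambda$ is the least global dimension of $\End_\Lambda(G)$, where $G$ is a generator-cogenerator. If this global dimension is $d$, then $d\geqslant2$ and every module $M$ has a resolution $0\to G_{d-2}\to\cdots\to G_0\to M\to0$ by summands of sums of copies of $G$, see \cite{Auslander}.

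\begin{thm}\label{tm:dimension}
Let $\Lambda$ be a finite dimensional algebra that is not semisimple, and suppose that $\HH^*(\Lambda)/\cN$ contains $n$ algebraically independent homogeneous elements. Then
\begin{enumerate}[(1)]
\item $n\leqslant\ell\ell(\Lambda)-1$;
\item $n\leqslant\repdim\Lambda-1$;
\item $n\leqslant2$ if $\Lambda$ is tame.
\end{enumerate}
The Krull dimension of $\HH^*(\Lambda)/\cN$ satisfies the same three inequalities.
\end{thm}

We use Koszul objects and the ghost lemma, following \cite{Rouquier,BIKO}. In \cite{BIKO} the ghost maps are obtained from a Noetherian hypothesis. Here we work instead at a generic point, in the spirit of Oppermann's families of modules \cite{Oppermann}. The key observation is that the equations of this point form a regular sequence on every module that is defined over $K$, finitely generated or not.

Assume that $n\geqslant1$. Algebraically independent homogeneous elements have positive degrees. After passing to powers, we lift them to elements $x_1,\ldots,x_n\in\HH^c(\Lambda)$ with $c>0$ even. They generate a polynomial ring $R$, which embeds in $E(\Lambda)$ by Property~\ref{pty:kernel}. Let $L$ be an algebraic closure of the field $K(a_1,\ldots,a_{n-1})$ of rational functions, and write $X_L=L\otimes X$. Put
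\[
y_i=x_i-a_ix_n\in\HH^c(\Lambda_L),\qquad u_i=x_i/x_n\qquad(1\leqslant i\leqslant n-1),
\]
where Hochschild cohomology of $\Lambda_L$ is taken over $L$.

\begin{lem}\label{lm:regular}
Let $N$ be any $R$-module and put $N'=N_L[x_n^{-1}]$. Then each $y_i$ acts injectively on $N'/(y_1,\ldots,y_{i-1})N'$. An element of $N$ with zero annihilator has non-zero image in $N'/(y_1,\ldots,y_{n-1})N'$.
\end{lem}

\begin{proof}
Up to a unit, $y_i=a_i-u_i$. The quotient of the module of polynomials $N[x_n^{-1}][a_1,\ldots,a_{n-1}]$ by $y_1,\ldots,y_{i-1}$ is $N[x_n^{-1}][a_i,\ldots,a_{n-1}]$. The element $a_i-u_i$ is monic in $a_i$, so it acts injectively on this quotient. The first assertion follows on tensoring over $K[a_1,\ldots,a_{n-1}]$ with the flat module $L$.

The last quotient is $L\otimes_{K[a_1,\ldots,a_{n-1}]}N[x_n^{-1}]$, with $a_i$ acting as $u_i$. An element of $N$ with zero annihilator generates a free $K[a_1,\ldots,a_{n-1}]$-submodule of $N[x_n^{-1}]$, so flatness gives the second assertion as well.
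\end{proof}

For $X$ and $X'$ in $D^b(\Lambda_L)$, put $\sH(X,X')=\Hom^*(X,X')[x_n^{-1}]$. This takes triangles in either variable to long exact sequences, and it vanishes when $X$ is perfect. Given a $\Lambda$-module $G$, we say that $X$ has \emph{$G$-length at most $j$} if there is a sequence of morphisms $0=X^{(0)}\to\cdots\to X^{(j)}=X$ whose cones are summands of finite sums of shifts of $G_L$.

\begin{prop}\label{prop:generic}
There is a $\Lambda_L$-module $M$, contained in the radical of a projective module, such that
\begin{enumerate}[(a)]
\item $\sH(M,S_L)$ is non-zero and is annihilated by $y_1,\ldots,y_{n-1}$;
\item there is no $\Lambda$-module $G$ for which $M$ has $G$-length at most $n-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $X_0=S_L$, and define $X_1,\ldots,X_{n-1}$ by triangles
\[
X_{i-1}[-c]\xrightarrow{\ y_i\ }X_{i-1}\longrightarrow X_i\xrightarrow{\ f_i\ }X_{i-1}[1-c].
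\]
Let $G$ be a $\Lambda$-module and apply Lemma~\ref{lm:regular} to $N=\Ext^*_\Lambda(G,S)$. By induction on $i$, the element $y_i$ acts injectively on $\sH(G_L,X_{i-1})$, so that
\begin{equation}\label{eq:ghost}
\sH(G_L,X_i)\cong\sH(G_L,S_L)/(y_1,\ldots,y_i)\qquad\text{and}\qquad\sH(G_L,f_i)=0.
\end{equation}
The same induction in the other variable, with $N=E(\Lambda)$, shows that composition with $f_i$ identifies $\sH(X_i,S_L)$ with a shift of $\sH(X_{i-1},S_L)/(y_i)$. Put $X=X_{n-1}$, and let $f$ be the composite of suitable shifts of $f_{n-1},\ldots,f_1$, from $X$ to a shift of $S_L$. Up to shift we then have
\[
\sH(X,S_L)\cong E(\Lambda)_L[x_n^{-1}]/(y_1,\ldots,y_{n-1}),
\]
with $f$ corresponding to the class of $1$. Since $R$ embeds in $E(\Lambda)$, Lemma~\ref{lm:regular} shows that $f\neq0$ in $\sH(X,S_L)$.

Truncating the minimal projective resolution of $X$ sufficiently far to the left gives a morphism $X\to M[r]$ with perfect cone, where $M$ is a submodule of the radical of a projective module. The functors $\sH(M[r],-)$ and $\sH(X,-)$ are then isomorphic, and (a) follows.

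We claim that if $V$ has $G$-length at most $j$, then $\sH(V,-)$ vanishes on any composite of $j$ morphisms on which $\sH(G_L,-)$ vanishes. This is clear for $j=0$. For $j\geqslant1$, take a triangle $V'\to V\to V''$ in which $V'$ and $V''$ have $G$-lengths at most $j-1$ and $1$. By induction, the image of an element of $\sH(V,-)$ under the first $j-1$ morphisms restricts to zero on $V'$. It therefore comes from $\sH(V'',-)$, and so it is annihilated by the last morphism. This proves the claim.

If $M$ had $G$-length at most $n-1$, the claim and \eqref{eq:ghost} would give $\sH(X,f)=0$. But $\sH(X,f)$ sends the identity of $X$ to $f\neq0$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:dimension}]
Let $M$ be as in Proposition~\ref{prop:generic}. Since $K$ is algebraically closed, extension of scalars to $L$ preserves radicals, Loewy lengths and global dimensions.

(1) The module $M$ has Loewy length at most $\ell\ell(\Lambda)-1$, so it has $S$-length at most $\ell\ell(\Lambda)-1$. By (b), $\ell\ell(\Lambda)-1\geqslant n$.

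(2) Let $G$ be a generator-cogenerator whose endomorphism algebra has global dimension $d=\repdim\Lambda$. The $\Lambda_L$-module $G_L$ has the same properties, so $M$ has $G$-length at most $d-1$. By (b), $d-1\geqslant n$.

(3) Suppose that $\Lambda$ is tame and that $n=3$. By (a), $M$ has an indecomposable summand $M'$ such that $\sH(M',S_L)\neq0$, and $u_1$ and $u_2$ act on this space as the scalars $a_1$ and $a_2$. By tameness there are finitely many $K[t]$-$\Lambda$-bimodules, free of finite rank over $K[t]$, such that every indecomposable $\Lambda$-module of dimension $\dim_LM'$ is a fibre of one of them at some $t=\lambda$; we allow constant families. This is a first order statement with parameters in $K$, so it remains true over the algebraically closed extension $L$. Hence $M'\cong L\otimes_FM''$ for a subfield $F=K(\lambda)$ of $L$ and a $\Lambda_F$-module $M''$. Then $\sH(M',S_L)=L\otimes_FN$, where $N=\Ext^*_{\Lambda_F}(M'',S_F)[x_3^{-1}]$. For a non-zero $v\in N$ we have $1\otimes u_iv=a_i\otimes v$, which forces $a_1,a_2\in F$. This is impossible, as $F$ has transcendence degree at most $1$ over $K$.

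Finally, a strict chain of prime ideals of length $j$ in $\HH^*(\Lambda)/\cN$ remains strict in some finitely generated graded subalgebra. By graded Noether normalisation, this subalgebra contains $j$ algebraically independent homogeneous elements. The last assertion follows.
\end{proof}

\begin{example}
Let $\Lambda$ be the exterior algebra on $n\geqslant1$ generators. It satisfies \Fg{} and $E(\Lambda)$ is a polynomial ring in $n$ variables, so $\HH^*(\Lambda)/\cN$ has Krull dimension $n$. Its Loewy length is $n+1$, and so is its representation dimension \cite{Rouquier}. For $n=2$ it is tame. Thus all three bounds are attained.
\end{example}

Etingof and Ostrik \cite{EO} conjectured that the cohomology ring of a finite dimensional Hopf algebra is finitely generated. We obtain the following consequence of their conjecture in every characteristic.

\begin{corollary}
Let $H$ be a finite dimensional Hopf algebra over $K$. Then $\Ext^*_H(K,K)$ has Krull dimension at most $\ell\ell(H)-1$.
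\end{corollary}

\begin{proof}
The ring $\Ext^*_H(K,K)$ is a graded subalgebra of $\HH^*(H)$, see \cite{GK}. A polynomial subring of $\HH^*(H)$ embeds in the Hochschild cohomology of one of the blocks of $H$. So Theorem~\ref{tm:dimension} bounds the number of algebraically independent homogeneous elements, and we conclude as at the end of its proof.
\end{proof}

\section*{Appendix. Deformations of the mesh relations}
\stepcounter{section}
\renewcommand{\thesection}{A}
\renewcommand{\thethm}{A.\arabic{thm}}

We prove here the two lemmas used in Consequence~\ref{csq:presentation}. Deformations of this kind were studied for preprojective algebras in \cite{BES}. Throughout, $\Gamma=\ZZ\Delta/G$ is a non-trivial component and $\M$ is its mesh algebra.

Since $\Delta$ is a tree, the vertices of $\ZZ\Delta$ can be given heights in $\ZZ$ so that each arrow raises the height by $1$. Then $\tau$ lowers heights by $2$, and the parity of the height defines a colouring $\varepsilon\colon\Delta_0\to\{\pm1\}$. Each $g\in G$ lowers all heights by the same integer $j(g)$, and induces an automorphism $\pi_g$ of $\Delta$. As $G$ is infinite cyclic and $\Gamma$ is finite, $g$ is determined by $j(g)$. There are two cases.
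\begin{enumerate}[(i)]
\item If $j(g)$ is even, then $\pi_g$ preserves the colouring and fixes a vertex of $\Delta$.
\item If $j(g)$ is odd, then $\pi_g$ fixes no vertex. So $\Delta$ has type $\mathbb A$ with an even number of vertices, and $\pi_g$ is the reflection. The arrows of $\ZZ\Delta$ over the middle edge form one $\sigma$-orbit, on which $g$ acts as $\sigma^{j(g)}$.
\end{enumerate}

\begin{lem}\label{lm:scalars}
Given $c_\alpha\in K^\times$ for each arrow $\alpha$ of $\Gamma$, there are $\lambda_\alpha,\mu_x\in K^\times$ such that $c_\alpha\lambda_\alpha\lambda_{\sigma\alpha}=\mu_{\mt(\alpha)}$ for all $\alpha$.
\end{lem}

\begin{proof}
We take $\mu$ to be constant on $\tau$-orbits, and solve for $\lambda$ on each $\sigma$-orbit separately. On a $\sigma$-orbit of odd length there is always a solution, since $K$ contains square roots. A $\sigma$-orbit that joins two distinct $\tau$-orbits $O$ and $O'$ has even length $2l$. It carries a solution if, and only if, $(\mu_O/\mu_{O'})^l$ is equal to the alternating product of its coefficients $c_\alpha$.

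Consider the graph whose vertices are the $\tau$-orbits and whose edges are the $\sigma$-orbits. If a generator of $G$ is as in (i), this graph is a tree. If it is as in (ii), the graph is a tree with one loop, and the loop is an orbit of odd length. In both cases we can choose the $\mu_O$ successively along the tree.
\end{proof}

We need two results on the preprojective algebra $\Pi$ of a Dynkin quiver, both for $\car K=0$. First, every trace on $\Pi$ vanishes on the radical \cite{MOV,EE}. Equivalently, $\dim_K\Pi/[\Pi,\Pi]$ is the number of simple modules, so this property is Morita invariant. Second, if $\pi$ is an automorphism of the quiver, then the skew group algebra $\Pi\rtimes\langle\pi\rangle$ is Morita equivalent to the preprojective algebra of a quiver \cite{RR,Demonet}. That quiver is a union of Dynkin quivers, because the algebra is finite dimensional. Hence every trace on $\Pi\rtimes\langle\pi\rangle$ vanishes on the radical.

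\begin{lem}\label{lm:rigid}
Suppose that $\car K=0$, and let $d\geqslant3$. Then the map
\[
\bigoplus_\alpha e_{\mt(\alpha)}\M_{d-1}e_{\mo(\alpha)}\longrightarrow\bigoplus_xe_x\M_de_{\tau x},\qquad(b_\alpha)\longmapsto\Bigl(\sum_{\mt(\alpha)=x}b_\alpha\,\sigma(\alpha)+\alpha\,b_{\sigma\alpha}\Bigr)_x,
\]
is surjective.
\end{lem}

\begin{proof}
Let $\xi$ be a linear form that vanishes on the image, extended by zero to the other spaces $e_x\M_de_w$. Then $\xi(\beta b)=-\xi(b\,\tau\beta)$ for all arrows $\beta$ and all $b\in\M_{d-1}$. Applying this $d$ times gives $\xi(p)=(-1)^d\xi(\tau p)$ for every path $p$ of length $d$.

Pull $\xi$ back to a $G$-invariant form on the mesh category of $\ZZ\Delta$. If it is non-zero on a path of length $d$ ending at $v$, then this path starts at $g\tau v$, where $g$ is the unique element of $G$ with $j(g)=d-2$. If there is no such element, then $\xi=0$. Otherwise we have, in $\ZZ\Delta$,
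\begin{equation}\label{eq:rotation}
\xi(\beta b)=-\xi(b\cdot g\tau\beta).
\end{equation}

\textbf{Case (1):} $d$ is even. Then $\xi$ is $\tau$-invariant, so it descends to the mesh algebra of $\ZZ\Delta/\langle\tau\rangle$. This is the preprojective algebra $\Pi$ of $\Delta$, oriented from one colour to the other, and $\pi=\pi_g$ preserves the orientation by (i). Put $\xi'(p)=\varepsilon(\mt(p))\xi(p)$ for paths $p$ of length $d$, and $\xi'=0$ in the other degrees. By \eqref{eq:rotation}, $\xi'(ab)=\xi'(b\,\pi(a))$ for all $a,b\in\Pi$. In particular $\xi'\circ\pi=\xi'$.

It follows that the linear form on $\Pi\rtimes\langle\pi\rangle$ that sends $a\pi^i$ to $\xi'(a)$ if $\pi^i=\pi$, and to $0$ otherwise, is a trace. It therefore vanishes on the radical, which contains $\Pi_d\,\pi$. Hence $\xi=0$.

\textbf{Case (2):} $d$ is odd. We are in the situation of (ii). Any path from $g\tau v$ to $v$ passes through one of the two middle rows of $\ZZ\Delta$. By \eqref{eq:rotation}, it suffices to consider those for which $v$ is in a middle row. In the mesh category of type $\mathbb A$, two paths with the same end points are equal up to sign. So it suffices to consider
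\[
q_\beta=\beta\,\sigma(\beta)\cdots\sigma^{d-1}(\beta),
\]
where $\beta$ lies over the middle edge. Since $g\tau\beta=\sigma^d\beta$, equation \eqref{eq:rotation} gives $\xi(q_\beta)=-\xi(q_{\sigma\beta})$. Therefore
\[
\xi(q_\beta)=\xi(gq_\beta)=\xi(q_{\sigma^{d-2}\beta})=(-1)^{d-2}\xi(q_\beta)=-\xi(q_\beta),
\]
and again $\xi=0$.
\end{proof}

\end{document}
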